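\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\F{\mathbb F}\def\H{\mathbb H}\def\P{\mathbb P}
\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cB{\mathcal B}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}
\def\End{\mathrm{End}}\def\dv{\mathrm{div}}\def\bx{\mathbf x}

\title{Points of low degree on modular and Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a non-special point of degree $d$ on the modular curve $X_0(p)$, or on the Shimura curve $X^D$, is Galois conjugate to its Atkin--Lehner image as soon as $p$, or $D$, exceeds a fixed power of $d$. It follows that the problem of uniformly bounding isogenies of prime degree reduces, in every degree, to the curves $X_0^+(p)$, and that $X_0(N)$ has no non-special quadratic points for large composite $N$.
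\end{abstract}

\section{Introduction}

Several rigidity properties of the $j$-function come down to the fact that Galois acts with open image on the Hecke orbit of a non-special point. For example, Harris \cite{Ha} deduced the categoricity of the two sorted $j$-function from Serre's open image theorem \cite{Se}, and showed that a statement of this kind is also necessary. Such theorems concern one point at a time. The question behind them is how the exceptional primes depend on the point, and one expects a bound in terms of its degree alone. For images in a Borel subgroup this is a question about points of low degree on $X_0(p)$. The parallel question for the Shimura curves $X^D$ is a case of Coleman's conjecture on endomorphism algebras (see \cite{BFGR}).

Consider the curve $X=X_0^D(N)$ over $\Q$, attached to an Eichler order of level $N$ in the indefinite rational quaternion algebra of discriminant $D$. We assume that $L:=DN$ is squarefree. Thus $D=1$ gives $X_0(N)$, and $N=1$ gives $X^D$. Let $w=w_L$ be the full Atkin--Lehner involution. Call a point \emph{special} if it is a cusp or a CM point. We prove the following.

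\begin{thm}\label{main}
There are absolute constants $c$ and $\kappa$ with the following property. Let $x$ be a non-special point of $X_0^D(N)$ of degree $d$ over $\Q$, where $DN>c\,d^{\kappa}$. Suppose that $d\le2$, or that every prime factor of $N$ exceeds $16d^3$. Then $wx$ is a Galois conjugate of $x$.
\end{thm}

In other words, $d$ is even and $x$ lifts a point of degree $d/2$ on $X/w$. The hypothesis on $N$ is empty for $X^D$, and is absorbed by the constants for $X_0(p)$. After enlarging $c$ we obtain:

\begin{cor}\label{isog}
Let $E$ be an elliptic curve without CM over a number field $K$ of degree $d$, and let $p>c\,d^\kappa$ be prime.
\begin{enumerate}
\item If $E\to E'$ is a $K$-rational isogeny of degree $p$, then an involution of the field $\Q(j(E),j(E'))$ exchanges $j(E)$ and $j(E')$.
\item The image of Galois on $E[p]$ contains $\SL_2(\F_p)$, unless it normalises a non-split Cartan subgroup or $E$ is geometrically $p$-isogenous to one of its conjugates.
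\end{enumerate}
\end{cor}

\begin{cor}\label{quad}
There is an absolute constant $L_0$ such that:
\begin{enumerate}
\item for every composite $N>L_0$, squarefree or not, all points of degree at most $2$ on $X_0(N)$ are special;
\item for $D>L_0$, every non-special quadratic point of $X^D$ lifts a rational point of $X^D/w_D$, and all rational points of $X^D/w_m$ are special for $m\mid D$, $m\ne D$.
\end{enumerate}
\end{cor}

In particular the quadratic isogenies conjecture (see \cite{AKM}) is equivalent to the assertion that $X_0^+(p)(\Q)$ consists of special points for all large primes $p$.

For $X_0(p)$ and $d=1$ the theorem is due to Mazur \cite{Ma}, with the sharp bound. Merel \cite{Me} treated $X_1(p)$ in every degree. His argument needs the point to reduce to a cusp, which is not available for $X_0(p)$, and $X^D$ has no cusps at all. Over a fixed number field there are results of Momose \cite{Mo} and, under GRH, of Larson and Vaintrob \cite{LV}. There are analogues for Shimura curves \cite{Jo,AM}. In all of these the bounds depend on the field. Parent and Yafaev \cite{PY} treated certain families of quotients $X^D/w_m$. The closest earlier result is that of Parent \cite{Par}: quadratic points of $X_0(p)$ which do not lift rational points of $X_0^+(p)$ have height $O(p^5\log p)$.

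\subsection{Strategy}

Like Bilu and Parent \cite{BP}, we set an upper bound for the height $h$ of $x$ against the lower bound of Masser and W\"ustholz. Like Parent, we obtain the upper bound by combining the rank zero quotient of the Jacobian with a repulsion principle. The argument has two halves.

First, the sum $\bx$ of the conjugates of $x$ is killed by an operator which acts on each newform $f$ as $L(f,1)$. The approximate functional equation writes this operator as a sum of Hecke operators, minus $w$ times another such sum. We make the first sum very short, so that the second is long, and we compute N\'eron--Tate pairings locally as Gross and Zagier do \cite{GZ}. If $\bx\neq w\bx$, the self-intersections of the conjugates leave a main term of size at least about $h/d$. The intersection numbers in the long sum have a favourable sign and can be dropped. So some conjugate of $x$ must meet a different point, in a short Hecke orbit of $\bx$, with intersection number comparable to $h$.

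Second, we show that distinct points of $X$ never meet so heavily. All the curves $X$ map to a fixed variety, and lift to each of its covers of level $\ell$. Two points which are close on $X$ remain close on these covers, and by monodromy this singles out a small proportion of the sheets. An auxiliary section, modelled on Vojta's divisor \cite{Vo}, then bounds the intersection. The complexity of this construction does not depend on $L$. Auxiliary constructions at a pair of conjugate points also occur, with $G$-functions, in recent work on the Zilber--Pink conjecture; see \cite{Pap} and the references there.

\subsection{Notation}

\begin{itemize}
\item $C$ denotes an absolute constant, which may change from line to line. The constants implied by $\ll$ and $O$ are absolute.
\item $Y$ is $X$ without its cusps, and $J$ is the Jacobian of $X$.
\item For a function of the places of a number field $K$ containing the data, we write $\int f_v\,dv=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}f_v$. Absolute values extend the usual ones on $\Q$.
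\item $\langle\ ,\ \rangle$ is the N\'eron--Tate pairing, normalised as minus the integral of N\'eron's local intersection symbols.
\item $\sigma(n)$ is the sum of the divisors of $n$, and $\psi(n)=[\SL_2(\Z):\Gamma_0(n)]$.
\end{itemize}

\section{Geometry and arithmetic}

\subsection{The curves}

Let $R$ be the Eichler order, $R_n$ the set of its elements of reduced norm $n$, and $\Gamma=R_1$, so that $Y(\C)=\Gamma\backslash\H$. There is $\varpi\in R$ with $\varpi^2=-L$. It normalises $R$ and induces $w$, and $\varpi^{-1}R$ is the dual of $R$ for the trace form.

A point $z=\Gamma\tau$ corresponds to the abelian surface $A_z=\C^2/R\binom{\tau}{1}$ with its action of $R$, and $\varpi$ defines a principal polarisation on $A_z$. If $D=1$ then $A_z=E_1\times E_2$, where $E_1\to E_2$ is the isogeny classified by $z$. If $z$ is non-special then $\End(A_z)=R$, and only scalars in $R\otimes\Q$ fix $\tau$.

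Let $h(z)$ be the stable Faltings height of $A_z$, normalised by an additive constant so that $h\ge1$. An isogeny of degree $n$ changes it by at most $\frac12\log n$ \cite{Fa}. The discriminant of the endomorphism ring of a principally polarised abelian surface is bounded by a polynomial in its height and the degree of its field of definition \cite{MW}. So for non-special $z$,
\begin{equation}\label{MW}
L\ll\big([\Q(z):\Q]\,h(z)\big)^{C}.
\end{equation}

Let $\omega$ be the determinant of the Hodge bundle of the family $A_z$. Let $\xi\in\mathrm{Pic}(X)\otimes\Q$ be the multiple of $\omega$ of degree one.

\subsection{Hecke operators}

For every $n\ge1$, prime to $L$ or not, put
$$T(n)\tau=\sum_{\rho\in\Gamma\backslash R_n}\rho\tau .$$
These correspondences are symmetric, are defined over $\Q$, and commute with $w$. We have $T(n)\xi=\deg T(n)\,\xi$ and $w\xi=\xi$ (if $D=1$ this uses the Manin--Drinfeld theorem). If $z'$ occurs in $T(n)z$ or in $wT(n)z$, then $|h(z')-h(z)|\le\log n$.

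\begin{lem}\label{deg}
We have $\deg T(n)\le n^3$, and for $u>0$ and $L\geq2$,
$$\sum_n\frac{\deg T(n)}{n}e^{-nu}\ll\frac{(\log L)^2}{u}.$$
\end{lem}

\begin{proof}
Suppose $D=1$. Then $\deg T(n)$ counts the isogenies $\theta:(E,G)\to(E',G')$ of degree $n$ from a given pair, with $\theta(G)\subset G'$. If $\ker\theta$ meets $G$ in a group of order $m$, there are at most $\sigma(n/m)$ choices for the kernel and $\psi(m)$ for $G'$. So
$$\deg T(n)\le\sum_{m\mid(n,N)}\psi(m)\sigma(n/m).$$
The count is local, and the primes dividing $D$ contribute a factor $1$, so this holds for all $D$. Now use $\sum_k\sigma(k)k^{-1}e^{-ku}\le\zeta(2)/u$ and $\sum_{m\mid N}\psi(m)/m^2\ll(\log L)^2$.
\end{proof}

\subsection{An operator which kills rational points}

\begin{pro}\label{kill}
For $B>0$ put $a_n=e^{-2\pi n/B}/n$ and $b_n=e^{-2\pi nB/L}/n$. Then for every $P\in J(\Q)\otimes\R$,
$$\sum_n a_nT(n)P=\sum_n b_n\,wT(n)P .$$
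\end{pro}

\begin{proof}
Let $\zeta_R(s)=\sum T(n)n^{-s}$ act on $H^0(X,\Omega^1)$, and put $\zeta_R^*(s)=(2\pi)^{-s}\Gamma(s)\zeta_R(s)$. The space is a sum of isotypic components, indexed by newforms $f$ of weight two. On each component, $\zeta_R$ is the finite part of the zeta integral of Godement and Jacquet for the characteristic function of $\widehat R$.

By \cite[Theorems 3.3 and 13.8]{GJ}, such an integral is $L(f,s)$ times a polynomial in the $p^{\pm s}$ for $p\mid L$. The completed integral is unchanged if we replace $s$ by $2-s$ and the test function by its Fourier transform. At the finite places the transform is $L^{-1}$ times the characteristic function of $\varpi^{-1}\widehat R$. The archimedean root number in weight two is $-1$. Hence
$$\zeta_R^*(s)=-L^{1-s}\,w\,\zeta_R^*(2-s).$$
On newforms of level $L$ this is Hecke's functional equation.

By Mellin inversion, $F(y)=\sum T(n)e^{-2\pi ny}$ satisfies $F(1/Ly)=-Ly^2wF(y)$. Splitting $\zeta_R(1)=2\pi\int_0^\infty F(y)\,dy$ at $y=1/B$ gives
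$$\zeta_R(1)=\sum a_nT(n)-\sum b_n\,wT(n).$$
This element of $\End(J)\otimes\R$ vanishes on each component with $L(f,1)=0$. The Jacobian is isogenous over $\Q$ to a product of the abelian varieties $A_f$. By the theorem of Kolyvagin and Logach\"ev \cite{KL} (see also \cite[Corollary 14.3]{Ka}), $A_f(\Q)$ is finite if $L(f,1)\ne0$ for some conjugate of $f$. So $\zeta_R(1)$ kills $J(\Q)\otimes\R$.
\end{proof}

\subsection{Distances in a Hecke orbit}

For non-special $z,z'$ let $n(z,z')$ be the least $n$ such that $z'$ occurs in $T(n)z$, or $\infty$ if there is none. The elements of $R$ carrying $\tau$ to $\tau'$ lie on one line. So $z'$ occurs in $T(n)z$ exactly when $n/n(z,z')$ is the square of an integer, and it then occurs once. For example $n(z,wz)=L$.

If $x$ has conjugates $x_1,\dots,x_d$, put
$$\cE(x)=\sum_{i,j}\Big(\frac1{n(x_i,x_j)}-\frac1{n(x_i,wx_j)}\Big).$$

\begin{lem}\label{energy}
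Suppose that $L>4$ and that $wx$ is not conjugate to $x$. If $d\le2$, or if every prime factor of $N$ exceeds $16d^3$, then $\cE(x)\ge1/(8d)$.
\end{lem}

\begin{proof}
If $d\le2$ then $\cE(x)\ge d(1-1/L-1/2)$, which is enough.

In the other case let $z_1,\dots,z_{2d}$ be the distinct points $x_i$ and $wx_i$, with signs $\epsilon=1$ and $\epsilon=-1$ respectively. Then $2\cE(x)=\sum\epsilon_i\epsilon_j/n(z_i,z_j)$. The terms in which $n(z_i,z_j)$ is not prime to $N$ have total size at most $1/(4d)$. Discard them. The remaining sum splits over classes of points, and it suffices to show that each class contributes at least $1/(2d)$.

A class embeds in a product of trees, one for each $p\nmid N$. This is the Bruhat--Tits tree if $p\nmid D$, and a single edge if $p\mid D$. We have $n(z_i,z_j)=\prod p^{\mathrm{dist}_p(z_i,z_j)}$. Retain each edge of the tree at $p$ independently with probability $1/p$. Call two points equivalent if they are joined by retained edges in every tree, which happens with probability $1/n(z_i,z_j)$. Our sum is then the expectation of the sum, over equivalence classes, of $(\sum\epsilon_i)^2$. So it is at least the probability that some point is equivalent to no other.

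Any set of two or more points has a projection to some tree which is not a single vertex. The convex hull of that projection has two leaves, so deleting one edge cuts off a non-empty part with at most half of the points. Repeating this, we isolate a point by deleting at most $\log_2(2d)$ edges. These edges are all absent with probability at least $1/(2d)$.
\end{proof}

\section{Description of the height pairing}

\subsection{Auxiliary level}

Assume that $L$ is large. Choose distinct primes $q_1,q_2\equiv11\bmod12$ which do not divide $L$, with $q_i\ll\log L$. Put $X_1=X_0^D(Nq_1q_2)$ and $L_1=Lq_1q_2$, and define $Y_1$, $A_z$, $h$, $\omega$ and $\xi$ as before. Let $\delta$ be the degree of $\omega$ on $X_1$. It is proportional to the hyperbolic area, and $L\ll\delta\ll L^2$.

The field $\F_{q_i}$ contains no root of unity of order $3$, $4$ or $6$. So in every characteristic the objects classified by $X_1$ have only the automorphisms $\pm1$. We use the following facts from \cite{DR,Bu,BC}.
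\begin{itemize}
\item $X_1$ has a regular semistable model over $\Z$, smooth outside $L_1$. The cusps are disjoint sections of the smooth locus.
\item The family $A_z$ extends over the completed strict local rings, as an abelian scheme or, at a cusp, as a product of Tate curves. So $\omega$ extends to the model.
\item For $p\mid L_1$ the dual graph is regular and has at least $\delta/6$ edges. It has two vertices if $p\nmid D$. If $p\mid D$ it is bipartite and $(p+1)$-regular, and its eigenvalues other than $\pm(p+1)$ are, up to sign, Hecke eigenvalues of cusp forms of weight two.
\end{itemize}
So the normalised Laplacian of the graph has spectral gap at least $1/20$. Also $\omega$ has the same degree on all components of a fibre. Indeed this degree is invariant under $w_p$ and under averaging by Hecke operators prime to $p$.

For each place $v$ and each $z\in Y_1(\C_v)$ we define a map $\iota_z$ from the open unit disc $|a|<1$ to $Y_1$, with $\iota_z(0)=z$. If $v$ is archimedean, it is the universal covering. If $v$ is finite, it parametrises the component of $z$ in the complement of the skeleton of $X_1$, unless that component contains a cusp. In that case let $u$ be the Tate parameter at the cusp, and define $\iota_z$ by $u=u(z)(1+a)$. For $z'\ne z$ put
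$$k_v(z,z')=\max\{-\log|a|:\ \iota_z(a)=z'\},$$
and $k_v(z,z')=0$ if there is no such $a$. Finally let $y_v(z)=\log^+|j(E_1)|_v+\log^+|j(E_2)|_v$ if $D=1$, and $y_v(z)=0$ if $D>1$. Then $\int y_v(z)\,dv\ll h(z)$.

\subsection{Green functions}

Let $\mu_v$ be the curvature of $\omega$ at $v$, divided by $\delta$. This is the hyperbolic probability measure if $v\mid\infty$, and the uniform measure on the vertices of the dual graph otherwise. Let $g_v(z,z')$ be the Green function of $\mu_v$, with mean zero and singularity $-\log|z-z'|$. For finite $v$ see \cite{Zh}.

\begin{lem}\label{green}
Let $z\ne z'$ be points of $Y_1(\C_v)$, and put $y=y_v(z)+y_v(z')$. If $v\mid p$, let $\varepsilon_p=\log p$ when $p\mid L_1$, and $\varepsilon_p=0$ otherwise. Then
\begin{align*}
-C\varepsilon_p(\log L)/\delta&\le g_v(z,z')\le k_v(z,z')+y/\sqrt L+C\varepsilon_p&&(v\mid p),\\
-C\log\big(L(2+y)\big)/\delta&\le g_v(z,z')\le k_v(z,z')+Cy/\sqrt L+C&&(v\mid\infty).
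\end{align*}
\end{lem}

\begin{proof}
Let $v\mid p$. Then $g_v$ is the sum of two terms. The first is $-\log|t(z)-t(z')|$ if the points lie in one component of the complement of the skeleton, with coordinate $t$, and is $0$ otherwise. It equals $k_v$, except in the disc of a cusp, where it is at most $k_v-\log|u(z)|$. At a cusp, the orders of the poles of $j(E_1)$ and $j(E_2)$ have product $L_1$. So $-\log|u(z)|\le y/\sqrt L$.

The second term is the Green function of the dual graph, whose edges have length $\log p$. It vanishes if $p\nmid L_1$. If the graph is $k$-regular with $r$ vertices, its value at two vertices is
$$\frac{\log p}{k}\int_0^\infty\Big(K_s-\frac1r\Big)ds,$$
where $K_s\ge0$ is the heat kernel and $|K_s-1/r|\le e^{-s/20}$. This is $O(\log p)$. Cutting the integral at $s=20\log r$ shows that it is at least $-C\log p\,\log(2r)/(kr)$, and $kr\ge\delta/3$. At other points of the graph, the Green function is a convex combination of these values plus a term between $0$ and $\log p$.

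Let $v\mid\infty$. Then $g_v=2\pi\int_0^\infty(K_s-1/\mathrm{vol})\,ds$, where $K_s\ge0$ is the hyperbolic heat kernel. Put $I=1+y/\sqrt L$. By the remark on pole orders, the heights of $z$ and $z'$ in each cusp, normalised to have width one, are $O(I)$. The group has no elliptic elements and has integral traces, so the injectivity radius is bounded below outside the cusps. It follows that $O(e^{2r}I)$ lifts of $z'$ lie within distance $r$ of a lift of $z$. Summing the heat kernel of $\H$ over these lifts gives
$$2\pi\int_0^1K_s(z,z')\,ds\le k_v(z,z')+O(I),\qquad K_1(z,z)+K_1(z',z')\ll I .$$
Selberg's bound $\lambda_1\ge3/16$ holds on $X_1$, by the Jacquet--Langlands correspondence if $D>1$. So $|K_s-1/\mathrm{vol}|\ll Ie^{-3s/16}$ for $s\ge1$. This gives the upper bound. For the lower bound, cut the integral at $s=C\log(LI)$ and use $K_s\ge0$ on the first part.
\end{proof}

\subsection{The global pairing}

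For non-special points $z,z'$ of $X$, possibly equal, define their \emph{contact} to be
$$k(z,z')=\sum\int k_v(z_1,z_1')\,dv ,$$
where the sum is over lifts $z_1,z_1'$ of $z,z'$ to $X_1$ with $z_1\ne z_1'$.

\begin{pro}\label{pair}
There is $C_0\ge0$, depending on $X$, such that the pairing
$$\{z,z'\}=\langle z-\xi,z'-\xi\rangle+C_0$$
has the following properties. Let $z,z'$ be non-special, and put $h^*=h(z)+h(z')$ and $\mathrm{Err}=(\log L)^C(1+h^*/\sqrt L)$.
\begin{enumerate}
\item If $z\ne z'$ then $-k(z,z')-\mathrm{Err}\le\{z,z'\}\le(\log L)^Ch^*/L$.
\item If $z=z'$ then $\{z,z\}\ge h(z)-k(z,z)-\mathrm{Err}$.
\end{enumerate}
\end{pro}

\begin{proof}
We work first on $X_1$. Put $(z\cdot z')=\int g_v(z,z')\,dv$ for $z\ne z'$. For an algebraic local parameter $t$ at $z$, put
$$(z\cdot z)=\int\lim_{z'\to z}\big(g_v(z,z')+\log|t(z')|_v\big)\,dv .$$
On divisors of degree zero supported in $Y_1$, this pairing is $-\langle\ ,\ \rangle$.

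Let $f$ be a non-zero section of $\omega^k$ with no zero at a cusp. Comparing Laplacians shows that $\log\|f(z)\|_v+g_v(z,\dv f)$ is constant, equal to $\int\log\|f\|_v\,d\mu_v$. Let $c(f)$ be the integral of this constant over $v$. Then $(z\cdot\dv f)=k\,h(z)+c(f)$. We represent $\xi$ by $\dv f/(k\delta)$ and find
\begin{equation}\label{NT}
\langle z-\xi,z'-\xi\rangle=-(z\cdot z')+\frac{h(z)+h(z')}{\delta}-C_1,\qquad C_1=\frac{h_f-c(f)/k}{\delta},
\end{equation}
where $h_f\ge1$ is the mean height of the zeros of $f$.

If $D=1$, take $f=E_4(\tau)E_4(L_1\tau)$. If $D>1$, take $f$ from a fixed finite set of integral Siegel cusp forms with no common zero in the Siegel half space. In both cases $\|f\|_v\le1$ at the finite places, and the archimedean mean of $\log\|f\|$ is bounded above. So $C_1\ge-C/\delta$.

Next we bound $(z\cdot z)$. The determinant of the Kodaira--Spencer map identifies the square of the tangent line at $z$ with $\omega_z^{-2}$. This puts norms on the tangent line, with $\int\log\|\partial_t\|_v\,dv=h(z)$. Let $a$ be the coordinate on the disc $\iota_z$. At a finite place $\|\partial_a\|_v\le1$, because the family extends over $\cO_{\C_v}[[a]]$. At an infinite place $\|\partial_a\|_v$ is an absolute constant. Therefore $\int\log|da/dt|_v\,dv\ge h(z)-C$. Since $k_v=-\log|a|$ near $z$, Lemma \ref{green} gives $(z\cdot z)\le-h(z)+\mathrm{Err}$.

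Now (\ref{NT}) and Lemma \ref{green} give the analogues of (1) and (2) on $X_1$, with the constant $\max(C_1,0)$. The degree $m$ of $X_1\to X$ is $O((\log L)^2)$, and lifting a point changes its height by $O(\log m)$. The N\'eron--Tate pairing on $X$ is $1/m$ times the sum of the pairings of the lifts. So we may take $C_0=m\max(C_1,0)$.
\end{proof}

\section{Small quantities}\label{small}

Suppose that Theorem \ref{main} is false. Then for each $i\ge1$ there is a counterexample $(X,x)$ with $L>i\,d^{\,i}$. We fix such a sequence and a non-principal ultrafilter. From now on all objects depend on $i$, and statements are meant for almost all $i$. An object is \emph{fixed} if it does not depend on $i$.

Call a quantity \emph{small} if it is bounded by a fixed power of $d\log L$. Then $L$ is not small, and by (\ref{MW}) neither is $h:=h(x)$. Call a quantity \emph{negligible} if it is at most $h/B$ for every small $B\ge1$. Small multiples of $\log h$ and of $h/\sqrt L$ are negligible. We write $c_v$ for any non-negative function of $v$ whose integral is at most a small multiple of $\log h$.

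A subscheme of a fixed $\P^r$ over $\overline\Q$ is \emph{small} if it is defined by forms of small degree and small logarithmic height. In the same way coherent sheaves, sections, morphisms and finite covers are small if they have presentations of small size, degree and height. A small point has small height. We need the following standard facts.

\begin{lem}\label{poly}
\begin{enumerate}
\item Smallness is preserved by products, intersections, images, inverse images, irreducible components, singular loci, and normalisation in a finite extension given by a small polynomial.
\item A small coherent sheaf $\mathcal F$ has a basis of small sections. If its support has dimension $n$, then for all $t$ beyond a small bound, $h^0(\mathcal F(t))$ differs from $\deg(\mathcal F)\,t^n/n!$ by at most a small multiple of $t^{n-1}$.
\item The rules for local heights $\lambda_{W,v}$ of closed subschemes \cite{Si} hold for small subschemes, with errors of small integral. That is, $\lambda_W$ is monotone in $W$, additive for divisors and compatible with pull-back; intersection corresponds to minimum; and the local heights of a divisor integrate to the height of its line bundle.
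\end{enumerate}
\end{lem}

\begin{proof}
In a fixed number of variables, Gr\"obner bases, syzygies and certificates of ideal membership have polynomially bounded degree \cite{He,Du}. They are therefore solutions of linear systems of polynomial size, and have polynomially bounded height by Cramer's rule. Factors of polynomials are controlled by Gelfond's inequality. This gives (1) apart from normalisation. It also gives small free resolutions, and hence (2).

For normalisation, project finitely to a projective space. On each affine chart the integral closure lies in an order with one generator, divided by the discriminant. It is cut out there by linear conditions on a small number of Puiseux coefficients along the components of the discriminant. These coefficients are small by Eisenstein's theorem (see \cite{BB}).

Each rule in (3) is proved by evaluating a certificate of ideal membership at the point, and the error is the local size of that certificate.
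\end{proof}

\section{Bounding the contact}

\begin{pro}\label{contact}
Let $z\ne z'$ be non-special points of $X_1(\overline\Q)$ with heights between $h/2$ and $2h$. Then $\int k_v(z,z')\,dv$ is negligible.
\end{pro}

The proof occupies this section. We write $k_v$ for $k_v(z,z')$, and $R$ now denotes the Eichler order of $X_1$.

\subsection{A fixed ambient variety}

Let $\nu\in\{3,5\}$. If $D>1$, let $S$ be the moduli space of principally polarised abelian surfaces with symplectic level $\nu$ structure. If $D=1$, let $S=Y(\nu)^2$. Fix a smooth projective toroidal compactification $\overline S$ whose boundary has strict normal crossings; for $D=1$ take $X(\nu)^2$. Local monodromy at the boundary is unipotent. A Weil height on $\overline S$ is, on $S$, at most a constant times the Faltings height \cite{Fa}.

We also use the following estimate of Mumford \cite[\S3]{Mu}. Let $\eta\ge0$ be minus the logarithm of the distance to the boundary. Then
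\begin{equation}\label{good}
\parbox{0.8\textwidth}{the invariant metric on $S(\C)$, and a smooth metric on the logarithmic tangent bundle of $\overline S$, agree up to a factor $C(2+\eta)^C$.}
\end{equation}

Use $\nu=5$ at the places above $3$, and $\nu=3$ at the others. A level $\nu$ structure on $A_z$ then extends over the disc $\iota_z$, and if $k_v>0$ it induces one on $A_{z'}$. There are boundedly many possibilities. So we may choose $\nu$ and level structures on both surfaces, giving points $s,s'\in S$, and consider only those $v$ at which the disc joins $s$ to $s'$. We set $k_v=0$ at the other places. Write $e$ and $e'$ for the actions of $R$ on the two surfaces.

A \emph{chart} is an affine open set $U\subset\overline S$ with a finite set of generators of its coordinate ring. We require these to include equations $u_1,\dots,u_k$ for the boundary components which meet $U$.

\begin{lem}\label{disc}
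There is a fixed finite set of charts such that, for each $v$, the disc $|a|<e^{-c_v}$ maps to one of them, and the generators have absolute value at most $e^{c_v}$ on it.
\end{lem}

\begin{proof}
At a finite place the whole disc reduces to one point of the moduli scheme over $\Z[\zeta_\nu,1/\nu]$, which is a model of $S$ if $D>1$ and of $\overline S$ if $D=1$. Take the charts from an affine cover of this model.

At an infinite place the map from the disc is Lipschitz for the invariant metrics. By (\ref{good}), the image of the disc of radius $C^{-1}(2+\eta(s))^{-C}$ lies in one member of a fixed finite cover of $\overline S(\C)$ by compact subsets of charts. The archimedean integral of $\eta(s)$ is $O(h)$, so that of $\log(2+\eta(s))$ is $O(\log h)$.
\end{proof}

Blow up $\overline S\times\overline S$ along the square of each boundary component. Over a chart this introduces the functions $u_i'/u_i$, where a prime refers to the second factor. The diagonal lifts to the blow-up, and there it is defined by the differences of the generators and the functions $u_i'/u_i-1$. Blow up this lifted diagonal as well. We obtain a fixed projective variety $\cB$ with a last exceptional divisor $W$. Two complex points of $S$ which form a pair near $W$ are joined by a \emph{short path}, along which the $u_i'/u_i$ stay near $1$.

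\subsection{Covers of level $\ell$}

Let $\ell>5$ be a small prime not dividing $L_1$. Let $S_\ell\to S$ be the finite \'etale cover which classifies four endomorphisms of the $\ell$-torsion. It is small. Indeed multiplication by $\ell$ is a composite of $O(\log\ell)$ additions, and $S_\ell$ is the quotient by $\GL_4(\F_\ell)$ of part of a bounded fibre power of the $\ell$-torsion. Choose a basis of $R$. Then $e$ and $e'$ define points $s_\ell,s_\ell'\in S_\ell$, and our discs lift to discs in $S_\ell$ joining them.

For a chart $U$, let $U_\ell$ be obtained by adjoining $\ell$-th roots of the $u_i$. By Abhyankar's lemma, the pull-back of $S_\ell$ extends to a finite \'etale cover $\widetilde U\to U_\ell$. Choose small generators $\phi$ of the coordinate ring of $\widetilde U$.

\begin{lem}\label{lift}
If $k_v>c_v$, then for some chart $s_\ell$ and $s_\ell'$ have lifts to $\widetilde U$ at which the generators are bounded by $e^{c_v}$, and
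$$|\phi-\phi'|_v\le e^{c_v-k_v},\qquad|{u_i'}^{1/\ell}/u_i^{1/\ell}-1|_v\le e^{c_v-k_v}.$$
\end{lem}

\begin{proof}
On the disc of Lemma \ref{disc}, the function $u_i$ is bounded and has no zero. After shrinking the disc again by a factor $e^{-c_v}$, it has an analytic $\ell$-th root whose ratio to its value at $0$ is $1+O(e^{c_v}|a|)$. At a finite place this follows from the binomial series, and at an infinite place from the Borel--Carath\'eodory inequality for $\log u_i$. So the disc lifts to $\widetilde U$. The $\phi$ satisfy small monic equations over $U$, so they are bounded by $e^{c_v}$ on the disc. Now apply the Schwarz lemma.
\end{proof}

This settles the case $s=s'$. In that case $e\ne e'$. The Rosati form on $R$ is integral and positive definite, with discriminant at most $L^C$, so $R$ has a basis of elements of norm at most $L^C$. Hence $e\equiv e'\bmod\ell$ for only $O(\log L)$ primes $\ell$, and there is a small $\ell$ with $s_\ell\ne s_\ell'$. Distinct points in a fibre of $\widetilde U\to U_\ell$ cannot be closer than $e^{-c_v}$, by Lemma \ref{poly}(3). Nor can distinct $\ell$-th roots of unity. So $k_v\le c_v$.

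From now on $s\ne s'$, and we regard $P=(s,s')$ as a point of $\cB\setminus W$. By Lemma \ref{lift},
\begin{equation}\label{base}
k_v\le\lambda_{W,v}(P)+c_v .
\end{equation}
Let $Z\subset\cB$ be a small irreducible subvariety containing $P$, of least possible dimension $n$. Then $1\le n\le6$, since $P$ is not a small point, and $P$ lies on no small proper subvariety of $Z$. Let $Z^\circ$ be the smooth locus of the part of $Z\setminus W$ over $S\times S$. Let $V$ be the normalisation of $Z$, and write $W$ also for the pull-back of $W$ to $V$. None of this depends on $\ell$.

Now pull back $S_\ell\times S_\ell$ to $Z^\circ$, and take the component containing $\widetilde P=(s_\ell,s_\ell')$. Let $\pi:\widetilde V\to V$ be the normalisation of $V$ in this cover, and let $m$ be its degree. Near a complex point of $W$, call a sheet of $\pi$ \emph{matched} if its two points of $S_\ell$ are joined by a lift of the short path. Since $\widetilde V$ is normal, the sheets through a given point of $\pi^{-1}W$ are either all matched or all unmatched. So
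$$\pi^*W=W_{\rm m}+W_{\rm u},$$
where the matched part $W_{\rm m}$ and the unmatched part $W_{\rm u}$ are small effective Cartier divisors with disjoint supports.

Over a chart, adjoin the $\ell$-th roots of the $u_i$ and $u_i'$ to $\widetilde V$ and normalise. A point at which $\phi=\phi'$ and ${u_i'}^{1/\ell}/u_i^{1/\ell}=1$ is matched. So these equations define a subscheme disjoint from the preimage of $W_{\rm u}$. By Lemmas \ref{lift} and \ref{poly}(3), $\min(k_v,\lambda_{W_{\rm u},v}(\widetilde P))\le c_v$. With (\ref{base}), this gives
\begin{equation}\label{matched}
k_v\le\lambda_{W_{\rm m},v}(\widetilde P)+c_v .
\end{equation}

\subsection{Monodromy}

\begin{lem}\label{mono}
For every small $B\ge1$ there is a small prime $\ell$ such that, near a general point of each component of $W\subset V$, at most $m/B$ sheets are matched.
\end{lem}

\begin{proof}
The number of components is small. So it suffices to show that, for each component, only a small number of primes fail. Take a base point of $Z^\circ(\C)$ near a general point of the component, and let $\Pi$ be the fundamental group. Identify the homology groups of the two surfaces by the short path. The two projections then give representations $\rho,\rho':\Pi\to\Sp_4(\Z)$. Both are trivial modulo $\nu$, so the image of $\rho\oplus\rho'$ is neat. In particular each of its subgroups has connected Zariski closure.

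\emph{Step 1: the image is generated by matrices whose entries have small logarithm.} Fix a finite cover of $S(\C)$ by simply connected semialgebraic open sets, with a basis of homology on each. There are finitely many transition matrices. The short paths can be chosen in a semialgebraic family, so they too give finitely many matrices. By the bounds of Milnor and Thom, the induced open sets of $Z^\circ(\C)$ and their intersections have a small number of connected components. So the monodromy is generated by loops of small length in their incidence graph.

By connectedness of Zariski closures, we can choose $r\le20$ of these loops, $\gamma_1,\dots,\gamma_r$, whose images generate a Zariski dense subgroup of the image of $\Pi$. Any positive powers of $\gamma_1,\dots,\gamma_r$ have the same property.

\emph{Step 2: over $\C$, the Zariski closure of $\rho(\Pi)$ contains $\SL_2\times\SL_2$.} The first projection $Z_1$ of $Z^\circ$ is small and contains $s$, so it is not a point. It is not contained in the special curve through $s$ which comes from $X_1$. For $A_z$ determines $z$ up to the Atkin--Lehner group, so that curve has degree at least $\sqrt L$ and is not small.

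The derived generic Mumford--Tate group of $Z_1$ therefore strictly contains that of $A_z$, which is a form of $\SL_2$. So it is $\Sp_4$ or a form of $\SL_2\times\SL_2$. The connected monodromy group is a non-trivial normal subgroup of it \cite{An}. If it were a single factor $\SL_2$, the surfaces would have a constant elliptic factor along $Z_1$. This is impossible: for $D>1$ the surface $A_z$ is simple, and for $D=1$ neither coordinate of $s$ is a small point.

\emph{Step 3: $\rho\ne\rho'$.} Otherwise the identification extends to an isomorphism of local systems on $Z^\circ$, respecting polarisations and level structures. By the theorem of the fixed part \cite{De}, its Hodge components are flat, so they have constant norm. Let the base point tend to $W$ along an analytic arc. By (\ref{good}), the invariant length of the short path tends to zero. So all components other than that of type $(0,0)$ vanish. The two projections of $Z^\circ$ then coincide, contrary to $s\ne s'$.

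\emph{Step 4: the elements $\theta(\gamma)=\rho(\gamma)^{-1}\rho'(\gamma)$ generate an algebra of dimension at least $5$.} We have
$$\rho(\gamma)^{-1}\theta(\gamma')\rho(\gamma)=\theta(\gamma'\gamma)\theta(\gamma)^{-1}.$$
So the Zariski closure of the group they generate is normalised by $\rho(\Pi)$. It is connected, and non-trivial by Step 3. Under $\SL_2\times\SL_2$, the Lie algebra $\mathfrak{sp}_4$ is the sum of the two factors $\mathfrak{sl}_2$ and an irreducible complement, and the complement generates $\mathfrak{sp}_4$. So our group contains one of the factors $\SL_2$. This spans an algebra $M_2(\C)\times\C$, of dimension $5$.

Let $K$ be a small number, to be chosen in Step 5. For any $k_1,\dots,k_r\le K$, the same algebra arises from the subgroup generated by the $\gamma_i^{k_i}$, by Zariski density. It is spanned by products of boundedly many $\theta(\gamma)$, where each $\gamma$ is a word of bounded length in these generators. So its dimension is witnessed by a non-zero integral minor with small logarithm. Exclude the primes dividing these minors, one for each of the $K^r$ tuples. We have excluded a small number of primes.

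\emph{Step 5: the remaining primes work.} The sheets of $\pi$ form an orbit $\Omega$ of $\Pi$ in the vector space $M_4(\F_\ell)^4\times M_4(\F_\ell)^4$. Its elements are pairs of unital embeddings of $R/\ell\cong M_2(\F_\ell)$, and the matched ones are those in the diagonal subspace. Suppose that they form a proportion more than $1/B$ of $\Omega$.

Let a subspace contain a proportion $\epsilon$ of $\Omega$. If it has at least $2/\epsilon$ distinct translates, then by inclusion and exclusion two of them meet in a proportion at least $\epsilon^2/5$. After translating back, we get a proper subspace of the original one which contains that proportion. This can be repeated at most $64$ times. So some subspace of the diagonal meets $\Omega$ and has a stabiliser of index at most $K:=(5B)^C$.

This stabiliser contains $\gamma_i^{k_i}$ for some $k_i\le K$. Let $(\bar e,\bar e)\in\Omega$ lie in the subspace. For each $\gamma$ in the stabiliser, $\gamma(\bar e,\bar e)$ is again diagonal, which means that $\theta(\gamma)$ commutes with the image of $\bar e$. But a unital copy of $M_2(\F_\ell)$ in $M_4(\F_\ell)$ has a commutant of dimension $4$. This contradicts Step 4.
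\end{proof}

\subsection{The auxiliary section}

\begin{proof}[Proof of Proposition \ref{contact}]
Fix a very ample divisor $M$ on $\cB$ such that $M-W$ is very ample, and put $M'=2M-W$. Let $b\ge1$ be a small bound for the intersection number ${M'}^{n-1}\cdot W$ on $V$. Let $B$ be small and much larger than $b$, and take $\ell$ from Lemma \ref{mono}. By the projection formula, on $\widetilde V$ we have
$$M^n\ge m,\qquad{M'}^{n-1}\cdot W_{\rm m}\le mb/B .$$

Let $\alpha\le\beta$ be positive integers. We look for a section of $\alpha M-\beta W_{\rm m}$. The line bundles of $W_{\rm m}$ and $\pi^*W$ agree on $W_{\rm m}$. So the number of linear conditions on a section of $\alpha M$ is at most
$$\sum_{0\le k<\beta}h^0(W_{\rm m},\alpha M-kW)\le\beta\,h^0(W_{\rm m},\beta M'),$$
since $\beta M'-(\alpha M-kW)$ is generated by its sections. By Lemma \ref{poly}(2), once $\alpha$ exceeds a small bound, this is at most $2\beta^nmb/B$, while $h^0(\widetilde V,\alpha M)\ge m\alpha^n/(2\,n!)$. So there is a non-zero small section with $\alpha$ and $\beta$ small and
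$$\beta/\alpha\gg(B/b)^{1/6}.$$

Its zero locus projects to a small proper subvariety of $Z$, which does not contain $P$. By Lemma \ref{poly}(3), therefore,
$$\int\lambda_{W_{\rm m},v}(\widetilde P)\,dv\le\frac\alpha\beta\,h_M(P)+\text{(small)} .$$
Here $h_M(P)\ll h$, because $\cB$ is fixed and $P$ lies on no exceptional divisor. By (\ref{matched}),
$$\int k_v\,dv\le C\,(b/B)^{1/6}\,h+\int c_v\,dv .$$
The number $b$ does not depend on $B$, and $B$ is an arbitrary small quantity. So the left side is negligible.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
We continue with the counterexamples of Section \ref{small}. Put $\bx=x_1+\dots+x_d$, and extend $\{\ ,\ \}$ bilinearly. It is positive semidefinite and Galois invariant. Put $H=\{x,x\}$. By Propositions \ref{pair}(2) and \ref{contact}, $H\ge h/2$.

Let $B$ be a fixed large power of $d\log L$. Apply Proposition \ref{kill} to $\bx-d\xi\in J(\Q)\otimes\Q$, and pair the result with $\bx-d\xi$. Since $B^2\le L$ we have $a_n\le b_n$. As $C_0\ge0$, it follows that
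\begin{equation}\label{final}
\sum_na_n\{T(n)\bx,\bx\}\le\sum_nb_n\{wT(n)\bx,\bx\}.
\end{equation}
We expand both sides into terms $\{z,x_j\}$.

On the right, the terms with $z=x_j$ contribute at most
$$\zeta(2)\,H\sum_{i,j}\frac1{n(x_i,wx_j)}.$$
The terms with $z\ne x_j$ contribute at most $d^2(\log L)^Ch/B$, by Proposition \ref{pair}(1) and Lemma \ref{deg}. Here we use $h(z)\le h+\log n$, and the rapid decay of $b_n$ for $n>L^2$.

On the left, $T(n)$ has norm at most $\deg T(n)\le n^3$ for the N\'eron--Tate pairing. So the terms with $n>B^2$ contribute $O(d^2H/B)$. The number of terms with $n\le B^2$ is small, and the points $z$ in them have height between $h/2$ and $2h$, as do their lifts to $X_1$. Among those with $z\ne x_j$, apply Propositions \ref{pair}(1) and \ref{contact} to the pair of lifts with the largest value of $\int k_v\,dv$. This shows that their sum is at least minus a negligible quantity. For every $n\geq1$ we have $\sum_ka_{nk^2}=\zeta(2)/n+O(B^{-1/2})$. So the terms with $z=x_j$ contribute
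$$\zeta(2)\,H\sum_{i,j}\frac1{n(x_i,x_j)}+O(d^2HB^{-1/2}).$$

Substituting in (\ref{final}) and dividing by $H$, we obtain
$$\cE(x)\ll d^2(\log L)^CB^{-1/2}.$$
If the power defining $B$ is large enough, this contradicts Lemma \ref{energy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{isog}]
The isogeny in (1) defines a non-special point $x\in X_0(p)$ with $\Q(x)=\Q(j(E),j(E'))$. By the theorem an automorphism of $\overline\Q$ sends $x$ to $wx$, and so exchanges $j(E)$ and $j(E')$.

For (2) we use the classification of subgroups of $\GL_2(\F_p)$. If the image lies in a Borel subgroup or normalises a split Cartan subgroup, apply (1) over an extension of $K$ of degree at most $2$. The projective image of inertia at $p$ contains an element of order $\gg p/d$ \cite[\S1]{Se}. So the projective image is not $A_4$, $S_4$ or $A_5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quad}]
Put $p_0=2^\kappa c$. Non-special points are fixed by no non-trivial Atkin--Lehner involution, so (2) is immediate from the theorem.

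For (1), let $(E,G)$ be a non-special point of $X_0(N)$ defined over a quadratic field, with conjugation $z\mapsto\bar z$. Suppose that a prime $p>p_0$ divides $N$. Then $\overline{j(E)}=j(E/G[p])$. If another prime $q$ divides $N$, the theorem at level $pq$ gives $\overline{j(E)}=j(E/G[pq])$. If $p^2\mid N$, we apply it to the two $p$-isogenies from $E/G[p]$ and get $j(E)=j(E/G[p^2])$. In both cases $E$ has CM, a contradiction.

So all prime factors $p$ of a composite $N$ are at most $p_0$. For each such $p$, some $X_0(p^k)$ has only finitely many points of degree at most $2$ \cite{Fr}. Serre's theorem, applied to the non-special ones, bounds the power of $p$ dividing $N$.
\end{proof}

\section{A final remark}

The theorem leaves open the points of low degree on $X/w$, which are expected to be special too. The newforms on this quotient have root number $-1$, so Proposition \ref{kill} says nothing about them. The same obstacle occurs for the normaliser of a non-split Cartan subgroup. These are exactly the two exceptions in Corollary \ref{isog}(2). Proposition \ref{contact} does not depend on the root number, so what is missing is a replacement for the rank zero quotient. We have also made no attempt to compute $c$ and $\kappa$.

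\end{document}
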